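\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step} #1.}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bT}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
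\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Osc}{Osc}

\begin{document}

\title[Strong approximation for the RCM]{The optimal rate in the quenched invariance principle for the Random Conductance Model with degenerate conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the speed of convergence in the quenched invariance principle for the variable speed random walk on $\Z^d$, $d\ge2$, among i.i.d.\ conductances. The conductances may vanish and need not be integrable. If the positive conductances are bounded away from zero, as on a supercritical percolation cluster, then in almost every environment the walk can be coupled with a Brownian motion so that up to time $T$ the two paths differ by at most a power of $\log T$. For a general law the optimal error is $T^{\alpha+o(1)}$, with an explicit exponent $\alpha$ that depends only on the lower tail of the law. We also obtain a quenched Berry-Esseen theorem on path space. The main analytic ingredients are polylogarithmic bounds on the harmonic coordinates, which require no moment condition, and a local limit theorem with relative error in the range of moderate deviations.
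\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The random conductance model is the random walk generated by a divergence-form difference operator with random coefficients. For independent conductances its scaling limit is known in full generality. Completing a long series of works (see the survey \cite{Bi11}), Andres, Barlow, Deuschel and Hambly \cite{ABDH13} proved a quenched invariance principle assuming only that the positive conductances percolate.

Quantitative results have mostly concerned the law of the walk at one time. For uniformly elliptic conductances and $d\ge3$, Mourrat \cite{Mo12} proved an annealed Berry-Esseen theorem with speed $t^{-1/5}$, up to logarithms. Andres and Neukamm \cite{AN19} treated degenerate, correlated conductances with many moments. They obtained the speed $t^{-1/5+\e}$ for $d\ge4$ and $t^{-1/10+\e}$ for $d=3$, and predicted that the optimal speed depends on the integrability of the conductances. On percolation clusters, Dario and Gu \cite{DG21} proved a local limit theorem with near-optimal additive error, building on \cite{AD18,Da21}. These developments belong to quantitative stochastic homogenization, see \cite{GO11,GNO15} and, for corrector bounds under moment conditions, the recent work \cite{GQ26}.

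An invariance principle, however, is a statement about paths, and its quantitative form is a coupling with Brownian motion. For sums of independent variables with exponential moments, Koml\'os, Major and Tusn\'ady \cite{KMT} constructed a coupling with error $O(\log T)$ up to time $T$; see \cite{Za98} for higher dimensions. The question of such a coupling in random environment is raised in \cite{Bi11}. The best answer known to us is due to Gu, Su and Xu \cite{GSX24}, who obtained a mean error $T^{1/3+o(1)}$ on percolation clusters.

In this paper we find the optimal exponent for every law covered by \cite{ABDH13}. On percolation clusters and in the uniformly elliptic case the error turns out to be polylogarithmic.

\subsection{The model}
Let $d\ge2$ and let $E_d$ be the set of nearest-neighbour edges of $\Z^d$. An environment is a family $\om=\{\om(e):e\in E_d\}$ of numbers in $[0,\infty)$. An edge is \emph{open} if $\om(e)>0$. We put $\om(x,y)=0$ if $x,y$ are not neighbours.

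\begin{assumption}\label{ass}
Under $\bP$ the conductances are i.i.d., and $\bP[\om(e)>0]$ exceeds the critical probability of bond percolation on $\Z^d$.
\end{assumption}

This assumption is in force throughout. Let $\cC$ be the infinite open cluster and $\bP^*=\bP[\,\cdot\mid0\in\cC]$. The variable speed random walk $X$ has generator
\[
\cL^\om f(x)=\sum_y\om(x,y)\big(f(y)-f(x)\big),
\]
and $P_x^\om$ denotes its law when started at $x$. By $W$ we denote a standard Brownian motion in $\R^d$.

\begin{theorem}[\cite{ABDH13}]\label{thm:ip}
There is a deterministic $\sigma>0$ such that for $\bP^*$-a.e.\ $\om$ the process $(T^{-1/2}X_{Tt})_{t\ge0}$ converges in law under $P_0^\om$ to $\sigma W$ as $T\to\infty$.
\end{theorem}

\subsection{Main results}
Set
\[
F(s):=\bP[0<\om(e)\le s],\qquad
k:=\begin{cases}2d&\text{if }\bP[\om(e)=0]=0,\\1&\text{otherwise,}\end{cases}
\]
and, with the convention $\log0=-\infty$,
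\[
\gamma:=\liminf_{s\downarrow0}\frac{\log F(s)}{\log s}\in[0,\infty],\qquad
\alpha:=\frac1{2(1+k\gamma)}\in[0,\tfrac12].
\]
A site whose total conductance is positive and of order at most $1/\tau$ acts as a trap. Such sites have density about $F(1/\tau)^k$. The walk enters one at rate at most about $1/\tau$ and then waits for a time of order at least $\tau$. This suggests that the waiting times up to time $T$ are controlled by
\[
\tau_*(T):=\inf\big\{\tau\ge1:\ T\,F(1/\tau)^k\le\tau\big\}.
\]
During a time $\tau$ a Brownian motion moves by $\sqrt\tau$. Our main result states that, up to logarithms, there is no other obstruction to a coupling.

\begin{theorem}[Strong approximation]\label{thm:main}
Suppose that $\gamma>0$. There is $c<\infty$ such that for $\bP^*$-a.e.\ $\om$ there is a coupling of $X$, under $P_0^\om$, with $W$ for which almost surely
\[
\sup_{t\le T}|X_t-\sigma W_t|=O\big(\tau_*(T)^{1/2}(\log T)^c\big)\qquad\text{as }T\to\infty.
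\]
In particular, the error is $O(T^{\alpha+\e})$ for every $\e>0$, and it is $O((\log T)^c)$ if $F(s)=0$ for some $s>0$.
\end{theorem}

The condition $\gamma>0$ means that $\bE[\om(e)^{-\delta};\,\om(e)>0]<\infty$ for some $\delta>0$. Nothing is assumed about large conductances. The exponent $\alpha$ cannot be improved, and for $\gamma=0$ there is no polynomial rate at all.

\begin{theorem}[Optimality]\label{thm:lower}
Suppose that $\gamma<\infty$. For $\bP^*$-a.e.\ $\om$ and every coupling of $X$, under $P_0^\om$, with $W$, the following hold almost surely.
\begin{enumerate}[(i)]
\item For every $\e>0$ we have $\limsup_{T\to\infty}T^{-\alpha+\e}\sup_{t\le T}|X_t-\sigma W_t|=\infty$.
\item If $\gamma>0$ and $F(s)\asymp s^\gamma$ as $s\downarrow0$, then for a deterministic $c<\infty$ and all large $T$,
\[
\sup_{t\le T}|X_t-\sigma W_t|\ge T^\alpha(\log T)^{-c}.
\]
\end{enumerate}
\end{theorem}

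Let $\Pi_T(\om)$ be the infimum of all $\e>0$ for which $X$, under $P_0^\om$, and $W$ can be coupled so that $\sup_{t\le T}|X_t-\sigma W_t|\le\e\sqrt T$ with probability at least $1-\e$. This is the coupling form of the L\'evy-Prokhorov distance between the rescaled paths.

\begin{corro}[Berry-Esseen theorem on path space]\label{cor:be}
Let $\gamma>0$ and $\e>0$. For $\bP^*$-a.e.\ $\om$ and all large $T$,
\[
\Pi_T(\om)\le T^{-\frac{k\gamma}{3+2k\gamma}+\e},
\]
where the fraction equals $\frac12$ if $\gamma=\infty$. If $F(s)=0$ for some $s>0$, then $\Pi_T(\om)\le T^{-1/2}(\log T)^c$.
\end{corro}

\begin{remark}
(i) The quenched Kolmogorov distance between $\xi\cdot X_T/\sqrt T$ and its Gaussian limit is at most $C\Pi_T$. For i.i.d.\ conductances, Corollary~\ref{cor:be} therefore improves on the exponent $1/5$ of \cite{Mo12,AN19} as soon as $k\gamma>1$, and it does so in every dimension $d\ge2$.

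(ii) We do not determine the power of the logarithm, and we do not prove the bound $O(\log T)$ of \cite{KMT}. Our proof uses independence, so it does not cover the correlated environments of \cite{AN19}.
\end{remark}

We now describe the proof. Fix a time horizon $T$, periodize the environment, and delete the traps of depth larger than $\tau$, where $\tau$ is slightly larger than $\tau_*(T)$. The walk is unlikely to notice either change before time $T$.

The first step is to show that the harmonic coordinates of this environment are within a power of $\log T$ of the Euclidean ones, uniformly in $\tau$. Small and large conductances are confined to small pockets, as in \cite{Ma08,BP07,ABDH13}. We combine this with the concentration method of \cite{GO11}, closed by a self-improving estimate in the spirit of \cite{GNO20,JO22}.

The second step is a local limit theorem with \emph{relative} error of order $\sqrt{\tau/t}$. It starts from an idea of \cite{AN19}: the centred carr\'e du champ of the harmonic coordinates is a divergence, so it can be paired with the gradient of the heat kernel. A relative error is needed because the walk makes many moderately large excursions before time $T$, and on those the known additive errors can exceed the main term.

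The last step is the dyadic scheme of \cite{KMT}, in the version for bridges used in \cite{LT07}. On an interval of length $t$, a relative error $\sqrt{\tau/t}$ in the law of the midpoint can be repaired by moving the midpoint by $\sqrt\tau$, up to logarithms. This cost does not depend on $t$, and there are only $\log T$ scales.

\subsection{Notation}
We write $|x|$ for the maximum norm, which is also used for diameters, and $B(x,r)=\{y\in\Z^d:|y-x|\le r\}$. For a function $u$ and an edge $e=\{x,x+e_i\}$ we put $\nabla u(e)=u(x+e_i)-u(x)$. The constants $c,C>0$ depend only on $d$ and the law of $\om(e)$. Throughout, $n$ is a large integer and
\[
T=2^n,\qquad L=n^4,\qquad \bT=[-T/2,T/2)^d\cap\Z^d.
\]
The letter $\La$ stands for $n^c$, with a constant $c$ that may change from one occurrence to the next. A subscript fixes its value within a proof. \emph{It never depends on the parameter $\tau$.} A quantity is \emph{negligible} if it is at most $Ce^{-cn^2}$. Finally, $A^+$ is the set of points within distance $CL$ of a set $A$.

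\subsection{Structure of the paper}
Section~\ref{sec:geo} describes the geometry of the environment. The harmonic coordinates are estimated in Section~\ref{sec:harm}, and the local limit theorem is proved in Section~\ref{sec:llt}. Section~\ref{sec:coup} contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:be}, and Section~\ref{sec:low} the proof of Theorem~\ref{thm:lower}. We conclude with examples in Section~\ref{sec:ex}.

\section{Geometry of the environment}\label{sec:geo}

From here to the end of Section~\ref{sec:per}, $\om$ denotes the $T$-periodic extension of the conductances $\om(x,x+e_i)$, $x\in\bT$, $1\le i\le d$.

\subsection{Backbone and pockets}
Given $K\ge1$, an edge is \emph{regular} if $K^{-1}\le\om(e)\le K$. The \emph{backbone} $\cS$ is the set of vertices whose cluster of regular edges has diameter larger than $L$. A \emph{backbone edge} is a regular edge with endpoints in $\cS$. A \emph{pocket} is a connected component, possibly a single vertex, of the graph on $\Z^d$ formed by the open edges that are not backbone edges.

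\begin{lemma}\label{lem:geo}
There are $K\ge1$ and $c>0$ such that, with probability at least $1-e^{-cL}$, the following hold for all $x\in\Z^d$.
\begin{enumerate}
\item[(G1)] $B(x,L)$ meets $\cS$, and any two points of $\cS\cap B(x,10L)$ are joined by backbone edges inside $B(x,20L)$.
\item[(G2)] The pocket of $x$ has diameter at most $L$.
\item[(G3)] If $d=2$ and $L\le r\le T/8$, then $B(x,2r)\setminus B(x,r)$ contains at least $cr$ regular circuits around $B(x,r)$. It also contains at least $cr$ dual circuits around $B(x,r)$ that cross only edges with $\om(e)\le K$. No edge is used by more than four circuits of either family.
\end{enumerate}
\end{lemma}

We fix this $K$ and call the event $\cG$.

\begin{proof}
Each property concerns less than one period. By a union bound it suffices to bound its failure probability by $Ce^{-cL}$, for $x=0$ and i.i.d.\ conductances on $\Z^d$. We use a standard fact on supercritical percolation, see \cite{PP96} and \cite[Section~7.4]{Gr99}. For fixed $b\ge1$, with probability at least $1-Ce^{-cm}$, the box $B(0,m)$ contains an open path of diameter larger than $m$, and all open paths of diameter at least $m$ in $B(0,bm)$ are connected within $B(0,bm)$.

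If $K$ is large, the regular edges are supercritical, and this fact gives (G1). In supercritical planar percolation, a rectangle of width $r$ and bounded aspect ratio has $cr$ edge-disjoint long crossings with probability at least $1-Ce^{-cr}$, see \cite[Theorem~11.1]{Ke82}. Applying this to four rectangles, for the regular edges and for the duals of the edges with $\om(e)\le K$, gives (G3).

For (G2) we argue as in \cite{Ma08,ABDH13}. Call $z\in\Z^d$ good if the above event, with $b=3$, holds for the open edges around $mz$, and all open edges in $B(mz,3m)$ are regular. Choose $m$ and then $K$ large. By \cite{LSS97} the good sites dominate a site percolation of density close to one. If $z$ lies in the infinite cluster of good sites, then every open path of diameter at least $m$ in $B(mz,3m)$ consists of backbone edges. So a pocket of diameter larger than $L$ at the origin yields a $*$-connected set of sites that contains $0$, has diameter at least $L/m-1$, and avoids the infinite good cluster. By the Peierls argument this has probability at most $Ce^{-cL}$.
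\end{proof}

\subsection{The reduced environment}
Let $\tau\in[K,T]$. A \emph{$\tau$-cluster} is a connected component for the edges with $\om(e)\ge1/\tau$. Let $V\supset\cS$ be the union of the $\tau$-clusters of diameter larger than $L$. Put $a(e)=\om(e)$ if both endpoints of $e$ lie in $V$, and $a(e)=0$ otherwise. Let $\cL$ be the generator on $V$ with conductances $a$. It is bounded, because $a$ is periodic. We write $Y$ for the corresponding walk and $p_t(x,y)$ for its transition probabilities, which are symmetric.

For the rest of this section we work on $\cG$. By (G2), every $x\in V$ is joined to $\cS$, inside its pocket, by edges with $a(e)\ge1/\tau$. In particular $V$ is connected. Let $\rho(x)$ be the point of $\cS$ nearest to $x$, with ties broken lexicographically, and let $\pi(x)$ be the lexicographically first point of the pocket of $x$. Both are within distance $L$ of $x$. For $u:V\to\R$ we put $\hat u=u\circ\rho$, a function on $\Z^d$, and
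\[
\cE_A(u)=\sum_{e\subset A}a(e)|\nabla u(e)|^2,\qquad
\cE^\circ_A(u)=\sum_{e\subset A}(a(e)\wedge1)|\nabla u(e)|^2 .
\]
The subscript is omitted if $A=\Z^d$. Norms $\|\cdot\|$ and brackets $\langle\cdot,\cdot\rangle$ of functions on $V$ refer to $\ell^2(V)$. Fix a smooth function $\zeta$ with $\mathbf 1_{[-1,1]^d}\le\zeta\le\mathbf 1_{[-2,2]^d}$.

\begin{lemma}\label{lem:poinc}
Let $u:V\to\R$.
\begin{enumerate}[(a)]
\item If $r\ge L$ and $y,z\in\cS\cap B(x,r)$, then $|u(y)-u(z)|^2\le Cr^d\cE^\circ_{B(x,r)^+}(u)$. For $y,z\in V\cap B(x,r)$ the same holds with an extra factor $\tau$.
\item For $A\subset\Z^d$ we have $\sum_{e\subset A}|\nabla\hat u(e)|^2\le\La\cE^\circ_{A^+}(u)$ and $\sum_{A\cap V}|u-\hat u|^2\le\La\tau\cE^\circ_{A^+}(u)$.
\item Let $r\ge L\vee\sqrt\tau$ be an integer, $\zeta_y=\zeta((\cdot-y)/r)$ and $u\in\ell^2(V)$. Then
\begin{equation}\label{eq:P}
\|u\|^2\le\La r^2\cE^\circ(u)+\La r^{-d}\sum_{y\in r\Z^d}\langle u,\zeta_y\rangle^2 .
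\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By (G1), the images under $\rho$ of two neighbours are joined by a backbone path nearby. Hence $y,z\in\cS$ are joined by a self-avoiding backbone path in $B(x,r)^+$. For $y,z\in V$ there is such a path with $a(e)\ge1/\tau$. The Cauchy-Schwarz inequality gives (a), and (b) follows by summation.

For (c), let $b$ be the mean of $\hat u$ on $B=B(y,2r)$. By (b) and the Poincar\'e inequality in $B$,
\[
\sum_{V\cap B}(u-b)^2\le\La(\tau+r^2)\cE^\circ_{B^+}(u).
\]
Since $\langle1,\zeta_y\rangle\ge r^d/\La$ by (G1), we also have $r^db^2\le\La r^{-d}\langle u,\zeta_y\rangle^2+\La\sum_{V\cap B}(u-b)^2$. Now sum over $y$.
\end{proof}

\begin{lemma}\label{lem:harm}
There is a constant $\beta>0$ such that, if $\cL u=0$ on $V$ and $CL\le r\le T/8$, then for all $x\in\Z^d$ and $b\in\R$,
\begin{align}
|u(x)-\hat u(x)|^2&\le\La\cE_{\{x\}^+}(u)\qquad\text{if }x\in V,\label{eq:mp}\\
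\cE_{B(x,r)}(u)&\le\La r^{-2}\sum_{B(x,3r)}|\hat u-b|^2,\label{eq:cacc}\\
\cE_{B(x,L)}(u)&\le\La r^{-2\beta}\cE_{B(x,r)}(u).\label{eq:decay}
\end{align}
\end{lemma}

\begin{proof}
By the maximum principle, $u(x)$ lies between the extreme values of $u$ on the backbone vertices in the pocket of $x$. So Lemma~\ref{lem:poinc}(a) gives \eqref{eq:mp}.

Let a bar denote the average over the two endpoints of an edge. For finitely supported $\chi$, testing the equation with $\chi^2(u-b)$ gives
\begin{equation}\label{eq:cacc0}
\sum_ea\,\overline{\chi^2}\,|\nabla u|^2\le4\sum_ea\,|\nabla\chi|^2\,(\bar u-b)^2 .
\end{equation}
Take $\chi=\chi_0\circ\pi$, where $\chi_0$ is a cut-off function on scale $r$. Then $\chi$ is constant on pockets, so only backbone edges contribute to the right-hand side. On these $a\le K$ and $|\nabla\chi|\le CL/r$. This proves \eqref{eq:cacc}.

We turn to \eqref{eq:decay}. For $d\ge3$ we work on spheres, as in \cite{BS20}. Let $r/4\le j\le r/2$ and $S_j=\{y:|y-x|=j\}$. As $S_j$ has dimension at least two, the effective resistance between any two of its points, for unit conductances, is at most $C\log j$. The maximum principle, \eqref{eq:mp} and Lemma~\ref{lem:poinc}(b) give
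\[
\big(\osc_{V\cap B(x,j)}u\big)^2\le\big(\osc_{V\cap S_j}u\big)^2\le\La\cE_{S_j^+}(u).
\]
Averaging over $j$ bounds the squared oscillation on $V\cap B(x,r/4)$ by $\La r^{-1}\cE_{B(x,r)}(u)$. It remains to apply \eqref{eq:cacc} on a scale of order $L$.

Let $d=2$ and $L\le j\le r/4$. In \eqref{eq:cacc0}, take for $\chi$ the average of the indicator functions of the interiors of the dual circuits in (G3) on scale $j$. This gives $\cE_{B(x,j)}(u)\le C(\osc_{V\cap B(x,2j)}u)^2$. By the maximum principle, this oscillation is at most the sum of $|\nabla u|$ along any of the regular circuits on scale $2j$. Averaging over these circuits and using the Cauchy-Schwarz inequality, we get
\[
\cE_{B(x,j)}(u)\le C\big(\cE_{B(x,4j)}(u)-\cE_{B(x,j)}(u)\big),
\]
with $C$ independent of $n$. Iteration yields \eqref{eq:decay}.
\end{proof}

\section{Bounds on the harmonic coordinates}\label{sec:harm}

On $\cG$ there is a map $\Psi:V\to\R^d$ such that $\cL\Psi=0$ and $\Psi(x)-x$ is periodic. It is obtained by minimizing the energy per period. It is unique once we require $\hat\Psi(x)-x$ to have mean zero on $\bT$. Define
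\[
g(x)=\sum_ya(x,y)\,(\Psi(y)-\Psi(x))^{\otimes2},\qquad
\theta=\frac{\#(V\cap\bT)}{T^d},\qquad
\Sigma=\frac1{\theta T^d}\sum_{x\in\bT}g(x),
\]
where $g=0$ outside $V$.

\begin{prop}\label{prop:harm}
For every $\tau\in[K,T]$ there is an event $\cG'=\cG'(n,\tau)\subset\cG$, whose complement has negligible probability, on which the following hold.
\begin{enumerate}[(a)]
\item $|\Psi(x)-x|\le\La$ and $|g(x)|\le\La$ for all $x\in V$.
\item $\theta$ and the eigenvalues of $\Sigma$ lie in $[\La^{-1},\La]$.
\item For every rectangle $Q\subset\bT$,
\[
\big|\#(V\cap Q)-\theta\,\#Q\big|+\Big|\sum_{x\in Q}g(x)-\theta\Sigma\,\#Q\Big|\le\La(\#Q)^{1/2}.
\]
\end{enumerate}
\end{prop}

We use (c) in the following form, which replaces the flux corrector.

\begin{corro}\label{cor:alloc}
On $\cG'$ the following hold.
\begin{enumerate}[(a)]
\item There are probability densities $m_z$, $z\in V$, on $\R^d$ such that $m_z$ is supported within distance $\La$ of $z$ and $\sum_zm_z=\theta$. Hence, for integrable $f\in C^1(\R^d)$,
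\begin{equation}\label{eq:quad}
\Big|\sum_{z\in V}f(z)-\theta\int f\Big|\le\La\sum_{z\in V}\ \sup_{|y-z|\le\La}|\nabla f(y)|.
\end{equation}
\item For $w\in\ell^1(V)$ we have $|\sum_Vw\,(g-\Sigma)|\le\La\Osc(w)$, where $\Osc(w)$ is the sum of $|w(z)-w(z')|$ over all $z,z'\in V$ with $|z-z'|\le\La$.
\end{enumerate}
\end{corro}

\subsection{Proof of Proposition~\ref{prop:harm}}
Fix $\xi$ with $|\xi|=1$ and put $u=\xi\cdot\Psi$. In this proof, $\cE(\cdot)$, its bilinear form, and sums over edges refer to one period. Let
\[
Z_r=\max_x\cE_{B(x,r)}(u)^{1/2},\qquad Z=Z_L .
\]
For deterministic periodic weights $h$, with $\ell^2$-norm $\|h\|$ over one period, consider
\[
U_1=\sum_eh(e)\nabla\hat u(e),\qquad U_2=\sum_eh(e)a(e)|\nabla u(e)|^2,\qquad U_3=\sum_{x\in\bT}h(x)\mathbf 1_V(x).
\]
All these variables are set to zero outside $\cG$. Comparing $u$ with $\xi\cdot\pi$, and using Lemma~\ref{lem:poinc}(b) for the lower bound, we find on $\cG$ that
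\begin{equation}\label{eq:crude}
T^d/\La\le\cE(u)\le\La T^d .
\end{equation}
Together with (G1) this proves (b). It also shows that $Z\le T^C$ and $|U_i|\le T^C\|h\|$.

\step1 Effect of resampling an edge.

A superscript $e$ refers to the environment in which $\om(e)$ and its periodic copies are replaced by an independent sample. Let $Z_*$ be the maximum of $Z$ and all $Z^e$. Suppose that $\om$ and all $\om^e$ lie in $\cG$.

The objects $\cS,V,a,\rho$ and the pockets agree for $\om$ and $\om^e$ at distance more than $4L$ from $e$ and its copies. Let $A$ be the union of all pockets that come within distance $5L$ of $e$. This set is the same in both environments, and every open edge leaving it is a backbone edge in both. Pick $y_e\in\cS\setminus A$ within distance $CL$ of $e$. Define $\tilde u$ on $V$ by $\tilde u=u^e$ outside $A$ and $\tilde u=u^e(y_e)$ on $A$, and likewise in every period. Then $w^e=\tilde u-u$ is periodic.

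Given a periodic function $v$ on $V$, define $\tilde v$ on $V^e$ by $\tilde v=v$ outside $A$ and $\tilde v=v(y_e)$ on $A$. As $u$ and $u^e$ are harmonic,
\[
\cE(w^e,v)=\cE(\tilde u,v)-\cE^e(u^e,\tilde v)
=\sum_{\text{edges leaving }A}a\,\big(\nabla\tilde u\,\nabla v-\nabla u^e\,\nabla\tilde v\big).
\]
Only values at backbone vertices occur on the right. Lemma~\ref{lem:poinc}(a), applied in each of the two environments, gives
\begin{equation}\label{eq:sens}
|\cE(w^e,v)|\le\La Z_*\,\cE_{e^+}(v)^{1/2}.
\end{equation}
The choice $v=w^e$ shows that $\cE(w^e)\le\La Z_*^2$. Next, let $J$ be a linear functional on periodic functions with $|J(w)|\le M\cE(w)^{1/2}$. Then $J=\cE(\cdot,v)$ for some $v$ with $\cE(v)\le M^2$, and \eqref{eq:sens} yields
\begin{equation}\label{eq:bessel}
\sum_e|J(w^e)|^2\le\La Z_*^2M^2 .
\end{equation}

\step2 Concentration.

Let $\|h\|_e$ be the $\ell^2$-norm of $h$ on $e^+$, so that $\sum_e\|h\|_e^2\le\La\|h\|^2$. In the situation of Step~1,
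\begin{align*}
U_1^e-U_1&=\sum_{e'}h\,\nabla\hat w^e+O(\La Z_*\|h\|_e),\\
U_2^e-U_2&=2\sum_{e'}h\,a\,\nabla u\,\nabla w^e+\sum_{e'}h\,a\,|\nabla w^e|^2+O(\La Z_*^2\|h\|_e),\\
U_3^e-U_3&=O(\La\|h\|_e).
\end{align*}
To the two terms that are linear in $w^e$ we apply \eqref{eq:bessel}, with $M=\La\|h\|$ and $M=2Z\|h\|$, respectively. For the quadratic term, consider the non-negative matrix with entries $a(e')|\nabla w^e(e')|^2$. Its sums over $e'$ equal $\cE(w^e)\le\La Z_*^2$. Its sums over $e$ are at most $\La Z_*^2$, by \eqref{eq:bessel} with $J(w)=a(e')^{1/2}\nabla w(e')$ and $M=1$. By Schur's test its operator norm is at most $\La Z_*^2$. Therefore $\sum_e(U_i^e-U_i)^2$ is at most $\La\|h\|^2$ times $Z_*^2$, $Z_*^4$ and $1$, for $i=1,2,3$, respectively.

We now use the moment form of the Efron-Stein inequality \cite[Theorem~2]{BBLM05}: for $q\ge2$,
\[
\|U-\bE U\|_{L^q}\le C\sqrt q\,\Big\|\Big(\sum_e(U^e-U)^2\Big)^{1/2}\Big\|_{L^q}.
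\]
Let $q=n^2$. The event that $\om$ or some $\om^e$ is not in $\cG$ contributes at most $T^Ce^{-cL/q}\|h\|\le\|h\|$. For this $q$, taking a maximum over $T^C$ variables increases a bound in $L^q$ or $L^{2q}$ by a factor at most two. In particular $\|Z_*\|_{L^{2q}}\le2\|Z\|_{L^{2q}}$. Hence
\begin{equation}\label{eq:conc}
\begin{aligned}
\|U_1-\bE U_1\|_{L^{2q}}&\le\La\big(1+\|Z\|_{L^{2q}}\big)\|h\|,\\
\|U_2-\bE U_2\|_{L^q}+\|U_3-\bE U_3\|_{L^q}&\le\La\big(1+\|Z\|_{L^{2q}}^2\big)\|h\|.
\end{aligned}
\end{equation}
Moreover, translation invariance and the periodicity of $\hat u(x)-\xi\cdot x$ give
\begin{equation}\label{eq:mean}
\bE\big[\mathbf 1_\cG\,\nabla\hat u(\{x,x+e_i\})\big]=\xi_i\,\bP[\cG].
\end{equation}

\step3 We show that $\|Z\|_{L^{2q}}\le\La$.

Let $r$ be a large power of $n$. In this step $\La$ does not depend on $r$. For $1\le s\le r/2$, let $S$ be the operator that averages over boxes of radius $s$. In \eqref{eq:cacc} write $\hat u=(\hat u-S\hat u)+S\hat u$. The norm of the first term on $B(x,3r)$ is at most $Cs$ times that of $\nabla\hat u$ on $B(x,4r)$, hence at most $\La sZ_r$. The second term has oscillation at most $Cr\max|S\nabla\hat u|$ there. So
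\[
Z_r\le\La_1\,\frac sr\,Z_r+\La_1r^{d/2}\max|S\nabla\hat u|.
\]
Choose $s=\lfloor r/(2\La_1)\rfloor$ and absorb the first term. Then \eqref{eq:decay} gives $Z\le\La r^{d/2-\beta}\max|S\nabla\hat u|$. Each value of $S\nabla\hat u$ is of the form $U_1$ with $\|h\|\le Cs^{-d/2}$. By \eqref{eq:conc} and \eqref{eq:mean},
\[
\|Z\|_{L^{2q}}\le\La_2r^{d/2}+\La_2r^{-\beta}\|Z\|_{L^{2q}} .
\]
The left-hand side is finite, and we choose $r$ with $\La_2r^{-\beta}\le1/2$.

\step4 Conclusion.

Let $G_x$ be the Green's function of the standard Laplacian on the torus, with pole $x$. Then $\hat u(x)-\xi\cdot x=U_1$ for $h=\nabla G_x$. We have $\|h\|^2\le Cn$, and $\bE U_1=0$ by \eqref{eq:mean}. So $\|\mathbf 1_\cG(\hat u(x)-\xi\cdot x)\|_{L^q}\le\La$. The sums over $Q$ in (c) are of the form $U_3$ and $U_2$ with $\|h\|\le C(\#Q)^{1/2}$, and their expectations are proportional to $\#Q$.

By Markov's inequality, a random variable exceeds twice its $L^q$-norm with probability at most $2^{-n^2}$. We take a union bound over $x$, over $Q$, and over $\xi\in\{e_i\}\cup\{e_i+e_j:i\ne j\}$. Then (a) follows from \eqref{eq:mp} and the bound on $Z$. Part (c) follows by polarization and by comparison with the case $Q=\bT$. \qed

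\subsection{Proof of Corollary~\ref{cor:alloc}}
Let $\mu$ be either $\mathbf 1_V$ or $\xi\cdot g\xi$ with $|\xi|=1$, and let $\bar\mu\ge1/\La$ be its mean. We transport $\mu$ to $\bar\mu$ times Lebesgue measure by the construction of \cite{AKT84}. Identify $x$ with the cube $x+[0,1)^d$ and bisect $\bT$ repeatedly, cycling through the coordinate directions. Since $d\ge2$, Proposition~\ref{prop:harm}(c) shows that the two halves of a rectangle of diameter $r\ge C\La_1$ carry fractions $\frac12+O(\La_1/r)$ of its mass. Stop at a diameter $r_0$ that is a large constant multiple of $\La_1$.

To each rectangle $Q$ we assign a rectangle $Q^*$ of volume $\mu(Q)/\bar\mu$. We start with $\bT^*=\bT$. When $Q$ is bisected, we cut $Q^*$ in the same direction, in the ratio of the two masses. The side lengths of $Q^*$ stay within a factor two of those of $Q$, because $\sum_r\La_1/r$ over dyadic $r\ge r_0$ is small. So each cut increases the maximal displacement of a face by at most $C\La_1$, and there are at most $dn$ generations. Spreading the mass of each final $Q$ uniformly over $Q^*$, and repeating this in every period, moves mass by at most $\La$.

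For $\mu=\mathbf 1_V$ this is (a). For (b), note that $\xi\cdot g\xi$ and $(\xi\cdot\Sigma\xi)\mathbf 1_V$ are transported to the same measure. Composing gives a transport plan between them with range at most $\La$ and entries at most $\La$. Polarization completes the proof. \qed

\section{A local limit theorem with relative error}\label{sec:llt}

In this section we work on $\cG'$. Let $\Gamma_t$ be the centred Gaussian density with covariance $t\Sigma$, and put
\[
\bar p_t=\theta^{-1}\Gamma_t,\qquad\eta_t=\sqrt{\tau/t}.
\]

\begin{prop}\label{prop:llt}
For every constant $b$ there are $\La_1,\La_2$ such that, for $\La_1\tau\le t\le T$ and $x,y\in V$ with $|y-x|\le n^b\sqrt t$,
\[
\Big|\frac{p_t(x,y)}{\bar p_t(y-x)}-1\Big|\le\La_2\,\eta_t .
\]
\end{prop}

By Proposition~\ref{prop:harm}(a), the martingale $\Psi(Y)$ has jumps at most $\La$ and predictable quadratic variation at most $\La t$. The exponential martingale inequality gives
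\begin{equation}\label{eq:tail}
P_x\Big[\sup_{s\le t}|Y_s-x|\ge R\sqrt t\Big]\le Ce^{-R/\La}\qquad\text{for }t\ge1,\ R>0.
\end{equation}
In particular, $p_t(x,\cdot)$ and $\bar p_t(\cdot-x)$ have negligible mass outside a box $B(x,\La\sqrt t)$.

\begin{proof}[Proof of Proposition~\ref{prop:llt}]
\step1 We claim that
\begin{equation}\label{eq:nash}
\|p_t(x,\cdot)\|^2+t\,\cE(p_t(x,\cdot))\le\La t^{-d/2}\qquad\text{for }\La\tau\le t\le T,
\end{equation}
and that
\begin{equation}\label{eq:osc}
\Osc(p_t(x,\cdot))\le\La\eta_t\qquad\text{for }0<t\le T.
\end{equation}

The function $I(t)=\|p_t(x,\cdot)\|^2$ satisfies $I'=-2\cE(p_t(x,\cdot))$ and $I(0)=1$. By \eqref{eq:P} we have $I\le-\La_3r^2I'+\La r^{-d}$, so $I(t)\le e^{-t/(\La_3r^2)}+\La r^{-d}$. Take $r=\lfloor(t/(\La_3n^2))^{1/2}\rfloor$, which is admissible for $t\ge\La\tau$. The spectral theorem gives $t\,\cE(p_t(x,\cdot))\le I(t/2)$, and \eqref{eq:nash} follows.

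For $t\le\La\tau$, the bound \eqref{eq:osc} is trivial, since $\Osc(p_t(x,\cdot))\le\La$. For larger $t$ we restrict the sum to $B(x,\La\sqrt t)$, at a negligible cost. The Cauchy-Schwarz inequality, Lemma~\ref{lem:poinc}(a) and \eqref{eq:nash} then bound it by $\La t^{d/4}(\tau\,t^{-d/2-1})^{1/2}=\La\eta_t$.

\step2 Smooth test functions.

Let $1\le r^2\le t\le T$, and let $f\in C^3(\R^d)$ be bounded with $\|\nabla^jf\|_\infty\le r^{-j}$ for $j=1,2,3$. We claim that
\begin{equation}\label{eq:smooth}
\big|E_x[f(Y_t)]-\Gamma_t*f(x)\big|\le\La\sqrt\tau\,t\,r^{-3}.
\end{equation}
Let $H_s=\Gamma_{t-s}*f$. Since $\cL\Psi=0$, Taylor's formula and Proposition~\ref{prop:harm}(a) give
\[
\frac d{ds}E_x\big[H_s(\Psi(Y_s))\big]=\frac12\sum_{z\in V}p_s(x,z)\,(g(z)-\Sigma):\nabla^2H_s(\Psi(z))+O(\La r^{-3}).
\]
By Corollary~\ref{cor:alloc}(b) and \eqref{eq:osc}, this is at most $\La r^{-2}\eta_s+\La r^{-3}$ in absolute value. Integrate over $s\in[0,t]$. Removing $\Psi$ at the two endpoints costs $\La/r$, and \eqref{eq:smooth} follows.

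\step3 Additive error.

Let $D_t(x,y)=p_t(x,y)-\bar p_t(y-x)$ and $\delta(t)=t^{d/4}\sup_x\|D_t(x,\cdot)\|$. We claim that
\begin{equation}\label{eq:add}
\sup_{x,y}|D_t(x,y)|\le\La\eta_t\,t^{-d/2}\qquad\text{for }\La\tau\le t\le T.
\end{equation}
We first prove a crude bound. Let $w=D_t(x,\cdot)$ and $L\vee\sqrt\tau\le r\le\sqrt t$. By \eqref{eq:nash} we have $\cE^\circ(w)\le\La t^{-d/2-1}$. By \eqref{eq:smooth} and \eqref{eq:quad} we have $|\langle w,\zeta_y\rangle|\le\La\sqrt\tau\,t\,r^{-3}$, while $\sum_y|\langle w,\zeta_y\rangle|\le\La$. So \eqref{eq:P} gives
\[
\delta(t)^2\le\La\,(r/\sqrt t)^2+\La\,(r/\sqrt t)^{-d-3}\,\eta_t .
\]
Choosing $r$ of order $\sqrt t\,\eta_t^{1/(d+5)}$, we obtain
\begin{equation}\label{eq:weak}
\delta(t)\le\La\eta_t^{1/(d+5)}.
\end{equation}

The semigroup property improves this. Regarding the kernels as symmetric matrices indexed by $V$, we have
\[
D_{2t}=D_t^2+(p_t\bar p_t-\bar p_{2t})+(\bar p_tp_t-\bar p_{2t})-(\bar p_t\bar p_t-\bar p_{2t}).
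\]
The entries of the three brackets are $O(\La\eta_tt^{-d/2})$. For the first two this is \eqref{eq:smooth} with $r=\sqrt t$, and for the third it is \eqref{eq:quad}. Hence
\begin{equation}\label{eq:square}
\sup|D_{2t}|\le t^{-d/2}\big(\delta(t)^2+\La\eta_t\big).
\end{equation}
By \eqref{eq:tail}, this implies $\delta(2t)\le\La_4(\delta(t)^2+\eta_t)$. By \eqref{eq:weak} there is $t_0=\La_5\tau$ with $\La_4\delta(t)\le1/4$ for $t\ge t_0$. For such $t$,
\[
\delta(2t)\le\tfrac14\delta(t)+\La_4\eta_t .
\]
On $[t_0,2t_0]$ we have $\delta(t)\le1\le\La\eta_t$, and $\eta_{2t}=\eta_t/\sqrt2$. By induction $\delta(t)\le\La\eta_t$ for all $t\in[t_0,T]$. Now \eqref{eq:square} gives \eqref{eq:add}.

\step4 Relative error.

Fix $x_0,y_0,t$ as in the proposition and put $\lambda=\Sigma^{-1}(y_0-x_0)/t$, so that $|\lambda|\le\La n^b/\sqrt t$. Let $s=t/m$, where $m$ is an integer power of $n$. Define
\[
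q(x,y)=e^{\lambda\cdot(y-x)-s\lambda\cdot\Sigma\lambda/2}\,p_s(x,y),\qquad
\bar q_j(x)=e^{\lambda\cdot x-js\lambda\cdot\Sigma\lambda/2}\,\bar p_{js}(x)=\bar p_{js}(x-js\Sigma\lambda).
\]
Since $|\lambda|\sqrt s\le\La n^b/\sqrt m$, we can fix $m$ so large that the exponential factor in $q$ is at most $2$ on a box $|y-x|\le\La\sqrt s$, and that, by \eqref{eq:tail}, $q(x,\cdot)$ and $\bar q_1(\cdot-x)$ have negligible mass outside this box. Then \eqref{eq:add} gives, for $s\ge\La\tau$,
\[
\sum_y|q(x,y)-\bar q_1(y-x)|+s^{d/2}\sup_y|q(x,y)-\bar q_1(y-x)|\le\La\eta_s .
\]
By \eqref{eq:quad} we have $\sum_y\bar q_1(y-x)\le1+\La\eta_s$, and
\[
\sum_{z\in V}\bar q_1(z-x)\,\bar q_j(y-z)=\bar q_{j+1}(y-x)+O(\La\eta_ss^{-d/2}).
\]
Thus the errors $\e_j=\sup_{x,y}|q^j(x,y)-\bar q_j(y-x)|$ of the matrix powers $q^j$ satisfy
\[
\e_1\le\La_6\eta_ss^{-d/2},\qquad\e_{j+1}\le(1+\La_6\eta_s)\e_j+\La_6\eta_ss^{-d/2}.
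\]
Choose $\La_1$ so large that $s\ge\La\tau$ and $m\La_6\eta_s\le1$ whenever $t\ge\La_1\tau$. Then $\e_m\le\La\eta_tt^{-d/2}$. Finally, $\bar q_m(y_0-x_0)=\bar p_t(0)\ge t^{-d/2}/\La$, and
\[
\frac{q^m(x_0,y_0)}{\bar q_m(y_0-x_0)}=\frac{p_t(x_0,y_0)}{\bar p_t(y_0-x_0)}.\qedhere
\]
\end{proof}

\section{Strong approximation: Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:be}}\label{sec:coup}

\subsection{Coupling in the reduced environment}\label{sec:per}

\begin{prop}\label{prop:coup}
On $\cG'$, for every $x\in V$, the walk $Y$ started at $x$ can be coupled with $W$ so that, outside an event of negligible probability,
\[
\sup_{t\le T}|Y_t-x-\Sigma^{1/2}W_t|\le\La\sqrt\tau .
\]
\end{prop}

The proof uses the following property of the Knothe coupling.

\begin{lemma}\label{lem:knothe}
Let $N$ be a non-degenerate Gaussian measure on $\R^d$ with covariance $\Theta$, let $\nu$ be a probability measure, and let $0\le\delta\le\e\le1/20$. Suppose that $N(U^c),\nu(U^c)\le\delta$ for some set $U$, and that on $U$ the measure $\nu$ has a density in $[1-\e,1+\e]$ with respect to $N$. Then $\nu$ and $N$ can be coupled within distance $C\e|\Theta|^{1/2}$, outside an event of probability $C\delta$.
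\end{lemma}

\begin{proof}
We may assume that $N$ is standard. Replace $\nu$ by the normalization of $\nu|_U+N|_{U^c}$. This changes $\nu$ by $O(\delta)$ in total variation, and the density is now $1+O(\e)$ everywhere.

Let $\Phi$ be the standard normal distribution function, and let $G$ be the conditional distribution function, under $\nu$, of a coordinate given the preceding ones. Both $G/\Phi$ and $(1-G)/(1-\Phi)$ are $1+O(\e)$. The derivative of $\log(\Phi/(1-\Phi))$ is bounded below by a positive constant, so $|\Phi^{-1}(G(z))-z|\le C\e$ for all $z$. Applying these maps to the coordinates produces a standard Gaussian vector.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coup}]
\step1 Coupling of one midpoint.

Fix $R=\La$ such that the bound in \eqref{eq:tail} is negligible. Let $t_*=\La_1\tau$ be a power of two, with $\La_1$ large. Let $t_*\le t\le T/2$ and $y,y'\in V$ with $|y-y'|\le R\sqrt{2t}$. The midpoint of the bridge from $y$ to $y'$ has the law
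\[
\nu(z)=\frac{p_t(y,z)\,p_t(z,y')}{p_{2t}(y,y')}.
\]
Put $o=(y+y')/2$. Proposition~\ref{prop:llt} gives $p_{2t}(y,y')\ge e^{-\La}$. By \eqref{eq:tail} we can therefore choose $R'=\La$ so that $\nu$ and $\Gamma_{t/2}(\cdot-o)$ have negligible mass at distance more than $R'\sqrt t$ from $o$. For $|z-o|\le3R'\sqrt t$, Proposition~\ref{prop:llt} gives
\[
\nu(z)=\theta^{-1}\Gamma_{t/2}(z-o)\,\big(1+O(\La\eta_t)\big).
\]
Now replace the point $z$ by a sample from the density $m_z$ of Corollary~\ref{cor:alloc}(a). This moves it by at most $\La$. Within distance $2R'\sqrt t$ of $o$, the resulting law has the density $\Gamma_{t/2}(\cdot-o)(1+O(\La\eta_t))$, because $\sum_zm_z=\theta$ and $|\nabla\log\Gamma_{t/2}(\cdot-o)|\le\La/\sqrt t$ in this region. If $\La_1$ is large, Lemma~\ref{lem:knothe} applies. It couples the midpoint, minus $o$, with a Gaussian vector of density $\Gamma_{t/2}$ within distance $\La\eta_t\sqrt t=\La\sqrt\tau$, outside a negligible event.

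If $|y-y'|>R\sqrt{2t}$, we use the independent coupling. If $t_*\le T$, the same argument couples $Y_T-x$ with a Gaussian vector of density $\Gamma_T$ within distance $\La\sqrt\tau$.

\step2 The dyadic construction.

If $t_*>T$, any coupling works, by \eqref{eq:tail}. Otherwise sample $Y$, and sample $B_T$ given $Y_T$ from the last coupling in Step~1. For each dyadic interval $I=[s,s+2t]\subset[0,T]$ with $t\ge t_*$, sample a vector $\xi_I$ given $(Y_s,Y_{s+t},Y_{s+2t})$ from the coupling in Step~1, using independent randomness each time.

Condition on $(Y_{2tj})_j$, on $B_T$, and on the $\xi_I$ of all longer intervals. By the Markov property, the midpoints of the intervals of length $2t$ are then independent and have the bridge laws $\nu$. So the corresponding $\xi_I$ are independent with density $\Gamma_{t/2}$. It follows that $B_T$ and all $\xi_I$ are independent Gaussian vectors. Put $B_0=0$ and
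\[
B_{s+t}=\tfrac12(B_s+B_{s+2t})+\xi_I,
\]
and interpolate between multiples of $t_*$ by independent Brownian bridges. By L\'evy's construction, $B=\Sigma^{1/2}W$ for a standard Brownian motion $W$.

There are at most $2T$ intervals. Outside a negligible event, all their increments are in the range of Step~1 and all couplings succeed. Each of the at most $n+1$ generations then increases $\max|Y-x-B|$ over the grid by at most $\La\sqrt\tau$. Between consecutive multiples of $t_*$, both paths move by at most $\La\sqrt{t_*}$, outside a negligible event.
\end{proof}

\subsection{Return to the original environment}
From now on $\om$ is again the original environment, and $\cG'$, $V$, $Y$, $\Sigma$ refer to its periodization. Let $\cT=\cT(n,\tau)$ be the union of those $\tau$-clusters of $\om$ that have diameter at most $L$ and are left by at least one open edge. Within $B(0,T/3)$ we have $\cC\setminus V\subset\cT$. So $X$ and $Y$, started at the same point of $\cC\cap V\cap B(0,T/4)$, can be coupled to agree until $X$ enters $\cT$ or leaves $B(0,T/4)$.

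\begin{lemma}\label{lem:traps}
There is $\La_0$ with the following property. Let $\tau=\tau_n\in[K,2^n]$ be any deterministic sequence. For $\bP^*$-a.e.\ $\om$ and all large $n$, the event $\cG'(n,\tau)$ holds, and
\[
\#(\cT\cap B(0,T))\le\La_0T^dF(1/\tau)^k,\qquad
P_0^\om[X\text{ visits $\cT$ by time }2T]\le\La_0\frac T\tau F(1/\tau)^k .
\]
\end{lemma}

\begin{proof}
If $0\in\cT$, then $B(0,L+1)$ contains at least $k$ edges with $0<\om(e)<1/\tau$. Here we use that a finite set has at least $2d$ boundary edges. Hence $\bP[0\in\cT]\le\La F(1/\tau)^k$.

A jump into $\cT$ from its complement crosses an edge with $\om(e)<1/\tau$. By stationarity and the symmetry of the transition probabilities, the expected number of such jumps by time $2T$, averaged over $\bP^*$, is at most $CT\tau^{-1}\bP[0\in\cT]$. Now apply Markov's inequality with a factor $n^2$, Proposition~\ref{prop:harm}, and the Borel-Cantelli lemma.
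\end{proof}

\begin{lemma}\label{lem:sigma}
Let $n'\in\{n,n+1\}$, and mark by a prime the objects belonging to $(n',\tau')$. On $\cG'(n,\tau)\cap\cG'(n',\tau')$ we have
\[
|\Sigma-\Sigma'|\le\La\big(T^{-1}+T^{-d}D\big),\qquad D:=\#\big((\cT\cup\cT')\cap B(0,T)\big).
\]
\end{lemma}

\begin{proof}
Let $Q=[0,T/4)^d\cap\Z^d$. Near $Q$ the two periodizations agree. By (G1) they have the same backbone there, and hence the same pockets. The sets $V$ and $V'$ differ there only at points of $\cT\cup\cT'$.

Fix $|\xi|=1$ and define $v$ on $V'$ pocket by pocket. On pockets not contained in $Q$, let $v=\xi\cdot\Psi'$. On pockets $P\subset Q$ with $P\cap V=P\cap V'$, let $v=\xi\cdot\Psi$. On the remaining pockets let $v=\xi\cdot\pi$. Then $|v(x)-\xi\cdot x|\le\La$, so every backbone edge contributes at most $\La$ to the energy of $v$. Every other edge lies within one pocket and also contributes at most $\La$, by Proposition~\ref{prop:harm}(a).

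The function $\xi\cdot\Psi'$ is harmonic and equals $v$ outside $Q$. So its energy on the edges meeting $Q$ is at most that of $v$. Except near the boundary of $Q$ and near $V\triangle V'$, the energy of $v$ is that of $\xi\cdot\Psi$. Hence
\[
\sum_Q\xi\cdot g'\xi\le\sum_Q\xi\cdot g\xi+\La(T^{d-1}+D).
\]
The same holds with the roles reversed, and $|\#(V\cap Q)-\#(V'\cap Q)|\le D$. Proposition~\ref{prop:harm}(b) and (c) now give the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The function $\tau_*$ is non-decreasing. By its definition,
\begin{equation}\label{eq:taustar}
\tau_*(2T)\le2\tau_*(T),\qquad F(1/\tau)^k\le2\tau_*(T)/T\quad\text{for }\tau\ge2\tau_*(T).
\end{equation}
Moreover, $\tau_*(T)\le T^{1/(1+k\gamma')}$ for $0<\gamma'<\gamma$ and large $T$, and $\tau_*$ is bounded if $F$ vanishes near zero. So the last sentence of the theorem follows from the first.

Put $\tau_n=2n^2\La_0\,\tau_*(2^n)$, which lies in $[K,2^n]$ for large $n$, and let $\Sigma_n$ be the corresponding matrix. Fix $\om$ for which the conclusions of Lemma~\ref{lem:traps} and Theorem~\ref{thm:ip} hold. By \eqref{eq:taustar}, for large $n$,
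\begin{equation}\label{eq:notrap}
P_0^\om[X\text{ visits $\cT(n,\tau_n)$ by time }2T]\le n^{-2}.
\end{equation}
Lemmas~\ref{lem:traps} and~\ref{lem:sigma} give $|\Sigma_n-\Sigma_{n+1}|\le\La\tau_*(T)/T$. The ratio $\tau_*(2^m)2^{-m}$ is non-increasing in $m$, and it lies between $2^{-m}$ and $2^{-cm}$. Summing separately over $n\le m\le Cn$ and over $m>Cn$, we see that $\Sigma_n$ converges to a limit $\Sigma_\infty$, and that
\begin{equation}\label{eq:sigmainf}
|\Sigma_n^{1/2}-\Sigma_\infty^{1/2}|\le\La|\Sigma_n-\Sigma_\infty|\le\La\tau_*(T)/T .
\end{equation}

We construct $(X,W)$ successively on the intervals $[T,2T]$, $T=2^n$. Up to a large initial time $2^{n_0}$ they are independent. Suppose that they are given up to time $T$. If $X_T\in V\cap B(0,T/8)$, we couple the continuation of $X$ with a walk $Y$ started at $X_T$, as described before Lemma~\ref{lem:traps}. Given $Y$, we sample the increments of $W$ on $[T,2T]$ from the coupling in Proposition~\ref{prop:coup}. Otherwise we continue $X$ and $W$ independently. In both cases each process continues with its correct law given the past, so this defines a coupling.

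By \eqref{eq:notrap} and \eqref{eq:tail}, outside an event of probability $2n^{-2}$ we are in the first case and $X$ agrees with $Y$ on the whole interval. Outside a further negligible event, the bound of Proposition~\ref{prop:coup} holds and $W$ moves by at most $n\sqrt T$ on the interval. With \eqref{eq:sigmainf} and $\tau_*(T)\le T$, we then have
\[
\sup_{T\le t\le2T}\big|X_t-X_T-\Sigma_\infty^{1/2}(W_t-W_T)\big|\le\La\sqrt{\tau_n}+\La\frac{\tau_*(T)}{\sqrt T}\le\La\sqrt{\tau_*(T)} .
\]
By the Borel-Cantelli lemma this holds almost surely for all large $n$. Summing over $n$ gives the bound in the theorem with $\Sigma_\infty^{1/2}$ in place of $\sigma$. This bound is $o(\sqrt T)$, so Theorem~\ref{thm:ip} shows that $\Sigma_\infty=\sigma^2\,\mathrm{Id}$. \qed

\subsection{Proof of Corollary~\ref{cor:be}}
It suffices to consider $T=2^n$. Let $0<\gamma'<\gamma$, $\kappa=k\gamma'$ and $\tau=T^{3/(3+2\kappa)}$. For large $n$ we have $F(1/\tau)^k\le\tau^{-\kappa}\le\tau/T$ and $\tau_*(T)\le\tau$. Lemma~\ref{lem:sigma}, applied to $(n,\tau)$ and $(n,\tau_n)$, and \eqref{eq:sigmainf} show that the matrix $\Sigma$ belonging to $(n,\tau)$ satisfies $|\Sigma^{1/2}-\sigma\,\mathrm{Id}|\le\La\tau/T$. By Proposition~\ref{prop:coup} and Lemma~\ref{lem:traps},
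\[
\Pi_T\le\La\sqrt{\tau/T}+\La T\tau^{-1-\kappa}\le\La T^{-\kappa/(3+2\kappa)}.
\]
Let $\gamma'\uparrow\gamma$. If $F$ vanishes near zero, take a large constant $\tau$ instead, for which $\cT$ is empty. \qed

\section{Optimality: Proof of Theorem~\ref{thm:lower}}\label{sec:low}

Put $f(\tau)=\bP[1/(2\tau)\le\om(e)<1/\tau]$.

\begin{prop}\label{prop:stuck}
There is $\La_*$ with the following property. Let $\tau\in[K,T]$ satisfy $Tf(\tau)^k\ge\La_*\tau$. For all $\om$ with $0\in\cC$ outside a set of negligible probability, with $P_0^\om$-probability at least $1-n^{-2}$, the walk stays in a set of diameter at most $L$ during some time interval of length $\tau n^{-3}$ in $[0,2T]$.
\end{prop}

\begin{proof}
Call $x\in\cS$ a \emph{gate} if, for $y=x+e_1$, all edges at $y$ have conductance less than $1/\tau$ and $\om(x,y)\ge1/(2\tau)$. Then $y\notin V$. The condition on the edges at $y$ has probability at least $cf(\tau)^k$. It is independent of the event that $x$ has a regular path of diameter larger than $L$ avoiding $y$, and this event has probability at least $c$. Sites at mutual distances larger than $3L$ are gates independently. So we can choose $r$ with $r^d\le\La f(\tau)^{-k}$ such that, outside a negligible set, $\cG'$ holds and every cube of side $r$ meeting $B(0,T/4)$ contains a gate. If $\La_*$ is large, then $r\le\sqrt T$.

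Let $w$ be supported in $V\cap B(0,T/4)$, and let $Q$ be such a cube, with gate $x_Q$. For unit conductances, the effective resistance between two points of $Q$ is at most $C\log r$. Lemma~\ref{lem:poinc}(b) therefore gives
\[
\sum_{V\cap Q}w^2\le\La r^dw(x_Q)^2+\La(r^d+\tau)\cE_{Q^+}(w)\le\La r^d\tau\Big(\frac{w(x_Q)^2}{2\tau}+\cE_{Q^+}(w)\Big).
\]
Sum over a partition into such cubes. The brackets add up to at most a constant times the Dirichlet form of $X$ killed on leaving $V\cap B(0,T/4)$. So the principal eigenvalue of the killed walk is at least $1/(\La r^d\tau)$, which exceeds $n^2/T$ if $\La_*$ is large. The probability of surviving until time $T$ is then at most $T^{d/2}e^{-n^2}$.

By \eqref{eq:tail}, the probability that $X$ leaves $B(0,T/4)$ by time $T$ before leaving $V$ is negligible. So, outside a negligible event, $X$ visits a $\tau$-cluster of diameter at most $L$ by time $T$. It leaves this cluster at rate at most $2d/\tau$. Hence it stays for a time $\tau n^{-3}$ with probability at least $1-2dn^{-3}$.
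\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $s=\tau n^{-3}$. The oscillation of $W$ on a given interval of length $s/2$ is less than $\sqrt s\,n^{-2}$ with probability at most $Ce^{-cn^4}$. So, outside a negligible event, $W$ oscillates by at least $\sqrt s\,n^{-2}$ on every interval of length $s$ in $[0,2T]$. This event concerns only $W$, and the event in Proposition~\ref{prop:stuck} concerns only $X$.

Consider any sequence of pairs $(n,\tau)$ as in Proposition~\ref{prop:stuck}, with distinct $n$. By the Borel-Cantelli lemma, for $\bP^*$-a.e.\ $\om$ and under every coupling, almost surely
\begin{equation}\label{eq:low}
\sup_{t\le2T}|X_t-\sigma W_t|\ge\sqrt\tau\,n^{-4}-L\qquad\text{for all but finitely many pairs.}
\end{equation}

For (i), let $\delta>0$. There are arbitrarily large $\tau$ with $f(\tau)\ge\tau^{-\gamma-\delta}$, since otherwise a dyadic summation would give $F(s)\le Cs^{\gamma+\delta}$. For such $\tau$, let $T$ be the smallest power of two above $\tau^{1+k(\gamma+2\delta)}$. Then \eqref{eq:low} applies along a subsequence. Letting $\delta\downarrow0$ along a sequence proves (i).

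In case (ii), every range of $C$ consecutive powers of two contains a $\tau$ with $f(\tau)\ge c\tau^{-\gamma}$. So for every large $n$ there is an admissible $\tau\ge T^{2\alpha}/\La$, and \eqref{eq:low} proves (ii).
\end{proof}

\section{Examples}\label{sec:ex}

\emph{Percolation and elliptic environments.} Suppose that $\om(e)\in\{0\}\cup[\lambda,\infty)$ for some $\lambda>0$. This includes supercritical Bernoulli percolation and all uniformly elliptic laws. The error in Theorem~\ref{thm:main} is $O((\log T)^c)$, even if $\bE[\om(e)]=\infty$.

\emph{Uniform conductances.} If $\om(e)$ is uniform on $[0,1]$, the optimal error is $T^{1/(4d+2)}$, up to powers of $\log T$. Now set each conductance to zero independently, with an arbitrarily small positive probability. Then a single weak edge can create a trap, and the optimal error becomes $T^{1/4}$, up to powers of $\log T$, in every dimension $d\ge2$.

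\emph{Log-normal conductances.} If $\log\om(e)$ is a standard Gaussian, then $\log F(1/\tau)$ and $\log f(\tau)$ are both asymptotic to $-\frac12(\log\tau)^2$. Theorem~\ref{thm:main} and \eqref{eq:low} show that the optimal error is $\exp\big((\frac12+o(1))\sqrt{(\log T)/d}\,\big)$.

\begin{thebibliography}{99}
\bibitem{AKT84} M.~Ajtai, J.~Koml\'os and G.~Tusn\'ady. On optimal matchings. \emph{Combinatorica} 4 (1984).
\bibitem{ABDH13} S.~Andres, M.~T. Barlow, J.-D. Deuschel and B.~M. Hambly. Invariance principle for the random conductance model. \emph{Probab. Theory Related Fields} 156 (2013).
\bibitem{AN19} S.~Andres and S.~Neukamm. Berry-Esseen theorem and quantitative homogenization for the random conductance model with degenerate conductances. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 7 (2019). arXiv:1706.09493.
\bibitem{AD18} S.~Armstrong and P.~Dario. Elliptic regularity and quantitative homogenization on percolation clusters. \emph{Comm. Pure Appl. Math.} 71 (2018).
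\bibitem{BS20} P.~Bella and M.~Sch\"affner. Quenched invariance principle for random walks among random degenerate conductances. \emph{Ann. Probab.} 48 (2020).
\bibitem{Bi11} M.~Biskup. Recent progress on the random conductance model. \emph{Probab. Surv.} 8 (2011).
\bibitem{BP07} M.~Biskup and T.~M. Prescott. Functional CLT for random walk among bounded random conductances. \emph{Electron. J. Probab.} 12 (2007).
\bibitem{BBLM05} S.~Boucheron, O.~Bousquet, G.~Lugosi and P.~Massart. Moment inequalities for functions of independent random variables. \emph{Ann. Probab.} 33 (2005).
\bibitem{Da21} P.~Dario. Optimal corrector estimates on percolation cluster. \emph{Ann. Appl. Probab.} 31 (2021).
\bibitem{DG21} P.~Dario and C.~Gu. Quantitative homogenization of the parabolic and elliptic Green's functions on percolation clusters. \emph{Ann. Probab.} 49 (2021).
\bibitem{GNO15} A.~Gloria, S.~Neukamm and F.~Otto. Quantification of ergodicity in stochastic homogenization: optimal bounds via spectral gap on Glauber dynamics. \emph{Invent. Math.} 199 (2015).
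\bibitem{GNO20} A.~Gloria, S.~Neukamm and F.~Otto. A regularity theory for random elliptic operators. \emph{Milan J. Math.} 88 (2020).
\bibitem{GO11} A.~Gloria and F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39 (2011).
\bibitem{GQ26} A.~Gloria and S.~Qi. Moment bounds on correctors for the degenerate random conductance model. arXiv:2605.20115 (2026).
\bibitem{Gr99} G.~Grimmett. \emph{Percolation}, second edition. Springer, 1999.
\bibitem{GSX24} C.~Gu, Z.~Su and R.~Xu. Coupling between Brownian motion and random walks on the infinite percolation cluster. Preprint (2024).
\bibitem{JO22} M.~Josien and F.~Otto. The annealed Calder\'on-Zygmund estimate as convenient tool in quantitative stochastic homogenization. \emph{J. Funct. Anal.} 283 (2022).
\bibitem{Ke82} H.~Kesten. \emph{Percolation Theory for Mathematicians}. Birkh\"auser, 1982.
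\bibitem{KMT} J.~Koml\'os, P.~Major and G.~Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF. I, II. \emph{Z. Wahrsch. Verw. Gebiete} 32 (1975) and 34 (1976).
\bibitem{LT07} G.~F. Lawler and J.~A. Trujillo Ferreras. Random walk loop soup. \emph{Trans. Amer. Math. Soc.} 359 (2007).
\bibitem{LSS97} T.~M. Liggett, R.~H. Schonmann and A.~M. Stacey. Domination by product measures. \emph{Ann. Probab.} 25 (1997).
\bibitem{Ma08} P.~Mathieu. Quenched invariance principles for random walks with random conductances. \emph{J. Stat. Phys.} 130 (2008).
\bibitem{Mo12} J.-C. Mourrat. A quantitative central limit theorem for the random walk among random conductances. \emph{Electron. J. Probab.} 17 (2012).
\bibitem{PP96} M.~D. Penrose and A.~Pisztora. Large deviations for discrete and continuous percolation. \emph{Adv. in Appl. Probab.} 28 (1996).
\bibitem{Za98} A.~Yu. Zaitsev. Multidimensional version of the results of Koml\'os, Major and Tusn\'ady for vectors with finite exponential moments. \emph{ESAIM Probab. Stat.} 2 (1998).
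\end{thebibliography}

\end{document}
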